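\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\AAA{\mathbb A}\def\BB{\mathbb B}\def\CC{\mathbb C}\def\HH{\mathbb H}
\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\Qb{\overline{\mathbb Q}}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\CH}{CH}\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}

\begin{document}
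\title{On higher regulators of symmetric squares of elliptic curves over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an elliptic curve without complex multiplication over a totally real field $F$, parametrized by a Shimura curve. Let $\eta$ be a quadratic character of $F$ which is odd at one or two real places and is not totally odd. We construct motivic classes for $\Sym^2h^1(A)\otimes\eta$ and express the determinant of their regulators through the non-critical value $L(\Sym^2A\otimes\eta,2)$. When the $j$-invariant of $A$ is not integral, this proves the formula conjectured by Beilinson, up to an algebraic factor. The degree of $F$ is arbitrary.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
For an even quadratic Dirichlet character $\chi$, the value $L(1,\chi)$ is an algebraic multiple of the logarithm of a unit. Beilinson's conjectures \cite{Bei} predict a formula of this kind for non-critical values of motivic $L$-functions, with motivic cohomology classes in place of units. The \emph{weak} conjecture asks for classes whose regulators give the predicted value, without asking that they span motivic cohomology.

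Beilinson proved such a formula at the near-central point for a product of two modular curves \cite[\S6]{Bei}. It covers $L(\Sym^2A\otimes\eta,2)$ for elliptic curves $A$ over $\QQ$. Ramakrishnan \cite{Ram85} treated Hilbert modular surfaces, and a recent case of rank two is in \cite{ABH}. The classes of Beilinson and Ramakrishnan are made from modular units. Over a totally real field $F\ne\QQ$ the Shimura curves have no cusps, so these units do not exist, and the Rankin--Selberg integral for the $L$-value lives on a different variety.

In this paper we prove the formula for twisted symmetric squares over totally real fields of any degree, when the expected rank is one or two. We compute the regulators by identifying them with periods of a harmonic form on an arithmetic quotient of hyperbolic $3$-space, or of its square.

\subsection{Statement of the main results}
Let $F$ be totally real of degree $d$, and let $K/F$ be a quadratic extension with character $\eta$. Let $\Sigma$ be the set of real places of $F$ which become complex in $K$, and put $r=|\Sigma|$. Let $A/F$ be an elliptic curve without complex multiplication over $\overline F$, attached to a cuspidal representation $\Pi$ of $\mathrm{PGL}_2(\AAA_F)$. Throughout the paper we assume:
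\begin{enumerate}
\item $r\in\{1,2\}$ and $r<d$;
\item $d$ is odd, or $\Pi$ is square-integrable at some finite place.
\end{enumerate}
Choose a non-zero invariant differential $\omega_A$ over $F$, and put $\Omega_v=i\int_{A_v(\CC)}\omega_A\wedge\overline{\omega_A}$ for $v\mid\infty$. For $u\in\Sigma$ fix an embedding $K\hookrightarrow\CC$ above $u$. On $(A\times A)_u(\CC)$ consider the real form
\[
\varpi_u=\Omega_u^{-1}\bigl(p_1^*\omega_A\wedge p_2^*\overline{\omega_A}-p_2^*\omega_A\wedge p_1^*\overline{\omega_A}\bigr),
\]
which spans the $(1,1)$-part of $\Sym^2H^1$. The regulator of $\Sym^2h^1(A)(2)\otimes\eta$ has the $r$ components
\[
\reg_u\colon\CH^2((A\times A)_K,1)\otimes\Qb\to\CC,\qquad
\sum_j(C_j,f_j)\mapsto\sum_j\int_{C_{j,u}(\CC)}\log|f_j|^2\,\varpi_u .
\]
We write $a\sim b$ if $a\in\Qb^\times b$.

\subsubsection{The geometric result}
Let $\HH_3$ be hyperbolic $3$-space. On $\HH_3^\Sigma$ let $*_u$ be the Hodge star in the variable $u$.

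\begin{theorem}\label{thm:geo}
There is a finite union $Y$ of compact arithmetic quotients of $\HH_3^\Sigma$, and a harmonic $r$-form $\omega$ on $Y$ with algebraic periods, attached to the base change $\Pi_K$, with the following property. There are classes $\xi_1,\dots,\xi_r$ in the $\eta$-eigenspace of $\CH^2((A\times A)_K,1)\otimes\Qb$, classes $c_1,\dots,c_r\in H_{r+1}(Y,\Qb)$ and numbers $\lambda_u\in\Qb^\times$ such that
\[
\reg_u(\xi_j)=\lambda_u\int_{c_j}*_u\omega\qquad(u\in\Sigma,\ 1\le j\le r),
\]
and this $r\times r$ matrix is invertible.
\end{theorem}

\subsubsection{The result on special values of $L$-functions}

\begin{theorem}\label{thm:L}
The classes of Theorem \ref{thm:geo} satisfy
\begin{equation}\label{eq:main}
\det\bigl(\reg_u(\xi_j)\bigr)\sim\pi^r\,\frac{L(\Sym^2A\otimes\eta,2)}{L(\Sym^2A,2)} .
\end{equation}
If $\Pi$ is square-integrable at a finite place, for instance if $j(A)$ is not integral, then
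\begin{equation}\label{eq:bei}
L(\Sym^2A\otimes\eta,2)\sim\pi^{d-r}\prod_{v\mid\infty}\Omega_v\cdot\det\bigl(\reg_u(\xi_j)\bigr).
\end{equation}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item Formula \eqref{eq:bei} is Beilinson's prediction. The conjectural value is the determinant obtained by pairing $F^1\Sym^2H^1_{dR}$ with the homology classes of the appropriate sign and with the extension classes. By Legendre's relation, a place $v\notin\Sigma$ contributes $\pi\Omega_v$, and the places of $\Sigma$ contribute $\prod_u\Omega_u\cdot\det(\reg_u(\xi_j))$.
\item The conjecture also predicts that the factor is rational and that the classes can be taken integral. We prove neither statement, and we give no upper bound for motivic cohomology.
\item Theorem \ref{thm:geo} is a relation of the kind conjectured by Prasanna and Venkatesh \cite{PV}. For $F=\QQ$, Horawa and Prasanna \cite{HP} connect that conjecture with the coherent cohomology of Siegel threefolds in weight two. The same cohomology underlies our proof.
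\end{itemize}
\end{remark}

\subsection{An overview of the proof}
Let $X$ be the Shimura surface of a quaternion algebra over $F$, viewed as a quadratic space. A linear relation among the coefficients of Jacobi forms of weight two gives rational functions on special curves of $X$. It also gives chains on totally geodesic submanifolds of $Y$. When the boundaries cancel on both sides, we obtain at once a higher Chow cycle on $X$ and a topological cycle on $Y$. Higher Chow cycles of this shape, built from Borcherds products, were introduced by Ma \cite{Ma}.

The regulator and the period are both governed by a $(0,1)$-form of weight two on $\Sp_4/F$. It is a theta lift, whose kernel is a transgression of the Kudla--Millson form as in \cite{KM,GS}. The lifts from $X$ and from $Y$ lie in the same automorphic representation, so regulator and period are proportional. The Rallis inner product formula gives the constant.

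The main point is to show that the regulators are independent. If they were not, a combination of these $(0,1)$-forms would have a formal $\bar\partial$-primitive with modular Fourier--Jacobi coefficients; compare \cite{San}. We show that the primitive converges, which contradicts harmonicity. For holomorphic series, automatic convergence is due to Bruinier and Raum \cite{BR}. We use Pollack's idea \cite{Pol} of proving it by a quantitative Sturm bound.

\subsection{Structure of the paper}
Section \ref{s:prelim} constructs $X$, $Y$ and the automorphic representations. Section \ref{s:theta} compares the two theta lifts. Section \ref{s:classes} constructs the motivic classes, and Section \ref{s:nonv} shows that their regulators are independent. Sections \ref{s:int}--\ref{s:main} compute the constants and prove the main results.

\section{Notations and Conventions}
\begin{itemize}
\item We put $\AAA=\AAA_F$. The symbol $\tr$ includes the trace from $F$ to $\QQ$, and $N$ is the norm to $\QQ$. We put $e(x)=\exp(2\pi i\tr x)$.
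\item $L$-functions have no archimedean factors, and $L(s,\Ad\otimes\chi)=L(\Sym^2A\otimes\chi,s+1)$. For $\chi$ of finite order this function is holomorphic and non-zero for $s\ge1$. The representations $\Pi$ and $\Pi_K$ are tempered and have no self-twists.
\item Hyperbolic spaces have curvature $-1$, and $dd^c=\frac i{2\pi}\partial\bar\partial$.
\item The variable $\tau$ lies in the Hilbert--Siegel half space of $\Sp_4/F$. We put $y=\mathrm{Im}\,\tau$ and $q^T=e(T\tau)$. We embed $\SL_2$ in $\Sp_4$ through the variable $\tau_{22}$.
\item A \emph{Jacobi form} of index $m\gg0$ and level $\mathfrak n$ is a holomorphic series $\sum_{T_{11}=m}c(T)q^T$ which has parallel weight $2$ for the principal congruence subgroup of level $\mathfrak n$ of the Jacobi group. These forms have a finite basis with algebraic coefficients \cite{Shi78b}.
\item The letters $C,c$ denote positive constants which may change from line to line.
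\end{itemize}

\section{Preliminaries}\label{s:prelim}

\subsection{Quadratic spaces and special cycles}
We use quadratic spaces $V/F$ of dimension $4$ of two types:
\begin{itemize}
\item[(I)] trivial discriminant, and signature $(2,2)$ at one place $u\in\Sigma$;
\item[(II)] discriminant character $\eta$, and signature $(3,1)$ at every place of $\Sigma$.
\end{itemize}
In both cases $V$ is positive definite at the other real places, so it is anisotropic. Let $\mathcal D$ be the space of oriented negative planes in type I, and of tuples of negative unit vectors in type II. For a small compact open subgroup $U\subset\OO(V)(\AAA_f)$ we have the compact oriented manifold
\[
M(V)=\SO(V)(F)\backslash\mathcal D\times\OO(V)(\AAA_f)/U .
\]
For $x\in V$ let $\mathcal D_x=\{z\in\mathcal D:z\perp x\}$, and let $\delta(x)$ be its current of integration. For $x=(x_1,x_2)$ put $T(x)=\frac12((x_i,x_j))$. A $U$-invariant Schwartz function $\varphi$ on $V(\AAA_f)^2$ is \emph{regular} if it vanishes whenever $\det T(x)=0$. For such $\varphi$ the special cycle $Z(T,\varphi)$ is given on $\mathcal D\times\{h\}$ by
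\[
\sum_{x\in V^2,\ T(x)=T}\varphi(h^{-1}x)\,\delta(x_1)\wedge\delta(x_2).
\]
It vanishes unless $T\gg0$. It is a zero-cycle in type I, and a sum of flat $r$-tori in type II. For $a\in\GL_2(F)$ with $\det a\gg0$,
\begin{equation}\label{eq:sym}
Z({}^taTa,\varphi)=Z(T,\varphi(\cdot\,a)).
\end{equation}
For $m\gg0$, let $Z_m$ be the quotient by $\SO(V)(F)$ of the set of triples $(x_1,z,hU)$ with $\frac12(x_1,x_1)=m$, $z\in\mathcal D_{x_1}$, and $h^{-1}x_1$ in a fixed large $U$-stable lattice. It is a compact manifold mapping to $M(V)$. If $T_{11}=m$, then $Z(T,\varphi)$ is the image of an evident cycle $\tilde Z(T,\varphi)$ on $Z_m$.

\begin{fact}\label{f:mod}
Suppose that the principal congruence subgroup of level $\mathfrak n$ of $\Sp_4$ fixes $\varphi$. Then $\sum_{T_{11}=m}[\tilde Z(T,\varphi)]q^T$ is a Jacobi form of level $\mathfrak n$. It has values in $\CH^1(Z_m)\otimes\CC$ in type I, and in $H_r(Z_m,\CC)$ in type II.
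\end{fact}

Indeed, decomposing $x_2$ along $Fx_1\oplus x_1^\perp$ reduces this to the modularity of special cycles of genus one for $x_1^\perp$. That is \cite{YZZ1} in type I and \cite{KM} in type II.

\subsection{The theta correspondence}
We use Howe duality freely, as well as the self-duality of irreducible representations of $\OO(V_v)$. Let $\sigma^{\rm hol}$ and $\sigma^{\rm gen}$ be the limits of discrete series of $\Sp_4(\RR)$ with minimal $\mathrm U(2)$-types $(2,2)$ and $(2,0)$. The type $(2,2)$ does not occur in $\sigma^{\rm gen}$.

\begin{fact}[\cite{Paul,SZ}]\label{f:loc}\leavevmode
\begin{enumerate}
\item The tempered representations with trivial infinitesimal character and the following minimal types have the following lifts. Here $\mathcal H_2$ is the space of harmonic binary quadratic forms.
\[
\begin{array}{|c|c|c|c|c|}\hline
\text{group}&\OO(4,0)&\OO(3,1)&\OO(3,1)&\OO(2,2)\\\hline
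\text{minimal type}&1&\wedge^2\CC^3\boxtimes1&\CC^3\boxtimes\mathrm{sgn}&\mathcal H_2\boxtimes1\\\hline
\text{lift}&\sigma^{\rm hol}&\sigma^{\rm hol}&\sigma^{\rm gen}&\sigma^{\rm gen}\\\hline
\end{array}
\]
The two representations of $\OO(3,1)$ differ by $\det$.
\item A representation of $\Sp_4(\RR)$ occurs with at most one quaternary space of given discriminant.
\item At a finite place, let $n(\rho)$ be the least $n$ such that $\rho$ lifts to $\Sp_{2n}$. Then $n(\rho)+n(\rho\otimes\det)=4$. For a representation of $\SL_2$, the dimensions of first occurrence in the two even Witt towers of given discriminant add up to $8$.
\end{enumerate}
\end{fact}

\begin{fact}[{\cite[Theorems 1.2, 1.3 and \S11]{GQT}}]\label{f:glob}
Let $\rho$ be an everywhere tempered irreducible automorphic representation of $\OO(V)(\AAA)$, and let $S$ be a large finite set of places.
\begin{enumerate}
\item If $\rho$ has a non-zero theta lift to $\SL_2$, then $L^S(s,\rho)$ has a pole at $s=1$.
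\item Suppose that $L^S(s,\rho)$ is holomorphic and non-zero at $s=1$. Then the lift of $\rho$ to $\Sp_4$ is cuspidal. It is non-zero, and then irreducible, exactly when all local lifts are non-zero. For factorizable data,
\begin{equation}\label{eq:rallis}
\|\theta(\Phi,f)\|^2=\frac{L^S(1,\rho)}{\zeta_F^S(2)\zeta_F^S(4)}\prod_{v\in S}\int_{\OO(V_v)}\langle h\Phi_v,\Phi_v\rangle\langle hf_v,f_v\rangle\,dh .
\end{equation}
\end{enumerate}
\end{fact}

The integrals converge absolutely. At a finite place the integral is a value of a doubling zeta integral. This is a rational function with algebraic coefficients if the data are defined over $\Qb$, so its value is then algebraic.

\subsection{The Shimura surface}
By assumption (2), there is a totally definite incoherent quaternion algebra $\BB$ over $\AAA$ whose Shimura curve parametrizes $A$. The parametrizations form a $\QQ$-model $\Pi_\BB$ of the Jacquet--Langlands transfer of $\Pi_f$ \cite[\S3.2]{YZZ2}.

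For $u\in\Sigma$ let $V_u$ be the quaternion algebra over $F$ obtained from $\BB$ by switching the invariant at $u$. With its norm form it is of type I, and $V_u(\AAA_f)=\BB_f$. There is a surface $X/F$ with $X_u(\CC)=M(V_u)$ for all $u\in\Sigma$. The curves $Z_m$ and the cycles $\tilde Z(T,\varphi)$ are defined over $F$, compatibly with these uniformizations. This follows from the functoriality of conjugation of Shimura varieties \cite[II.4--5]{Mil}; see also \cite[\S3.4]{YZZ2}.

The Shimura surface of $\SO(\BB_f)$ maps to the square of the Shimura curve. Let $\epsilon$ be $\eta$ composed with the spinor norm. By the reciprocity law for connected components, $\epsilon$ is a locally constant function defined over $K$, and $\mathrm{Gal}(K/F)$ changes its sign. Put
\[
\mathcal M=\mathrm{Ind}_{\SO(\BB_f)}^{\OO(\BB_f)}(\Pi_\BB\otimes\Pi_\BB\otimes\epsilon)\otimes\Qb .
\]
For $U$ small enough, an element $\mathfrak p\in\mathcal M$ is a $\Qb$-linear combination of morphisms from components of $X_K$ to $(A\times A)_K$. It transforms by $\eta$ under $\mathrm{Gal}(K/F)$.

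The form $\mathfrak p^*\varpi_u$ is harmonic and primitive. Since $A$ has no complex multiplication, it has integral zero on every algebraic curve, and its squared norm is algebraic. It is odd under reversing the orientation of negative planes, because complex conjugation fixes $\varpi_u$ and changes the sign of $\mathfrak p$.

\begin{proposition}\label{p:X}
There is an irreducible subrepresentation $\rho^X_f\subset\mathcal M$ with the following property. For each $u\in\Sigma$, the forms $\mathfrak p^*\varpi_u$ with $\mathfrak p\in\rho^X_f$ come from an automorphic representation $\rho^X_u$ of $\OO(V_u)(\AAA)$ whose lift to $\Sp_4$ is a non-zero cuspidal representation
\[
\sigma_u=\sigma_f\otimes\sigma^{\rm gen}_u\otimes\bigotimes_{v\mid\infty,\ v\neq u}\sigma^{\rm hol}_v .
\]
The representation $\sigma_f$ does not depend on $u$.
\end{proposition}

\begin{proof}
The main involution $\iota\in\OO(V_u)(F)$ has determinant $-1$. It exchanges the two Shimura curves, and exchanging the factors negates $\varpi_u$. So its action on $M(V_u)$ induces an involution of $\mathcal M$ which is independent of $u$ and commutes with $\OO(\BB_f)$. Take an irreducible subrepresentation in one of its eigenspaces. Twisting by $\det$ at one finite place preserves $\mathcal M$ and changes the eigenvalue.

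By Fact \ref{f:loc}(3), after finitely many such twists all finite local lifts to $\Sp_4$ are non-zero. The places where $A$ has trace of Frobenius zero have density zero. Hence there is an inert place at which our representation is spherical and its parameter $(\Ad\otimes\eta)\oplus\eta$ has no eigenvalue $1$. There $n(\rho)=n(\rho\otimes\det)=2$. Twisting at this place if necessary, we make $\iota$ act trivially.

The forms are then invariant under $\OO(V_u)(F)$. They generate a representation $\rho^X_u$ which is trivial at the definite places. At $u$ it has minimal type $\mathcal H_2\boxtimes1$, because the forms are primitive and odd. We have
\begin{equation}\label{eq:LX}
L^S(s,\rho_u^X)=L^S(s,\Ad\otimes\eta)L^S(s,\eta),
\end{equation}
so Facts \ref{f:loc} and \ref{f:glob} apply.
\end{proof}

\subsection{The hyperbolic manifold}
Let $W$ be of type II. Then $\mathrm{Spin}(W)=\mathrm{Res}_{K/F}\SL_1(D)$, where $D/K$ is a quaternion algebra ramified at all real places. Each component of $M(W)$ is covered by a congruence quotient $\Gamma\backslash\HH_3^\Sigma$ with $\Gamma\subset\SL_1(D)$.

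Suppose that $\Pi_K$ has a transfer $\Pi_D$ to $D^\times$. Let $\mathcal H$ be the space of harmonic $r$-forms on $M(W)$ whose pullbacks to these quotients are restrictions of forms attached to $\Pi_D$. A form is \emph{algebraic} if its periods are algebraic.

\begin{proposition}\label{p:Y}
There are a space $W$ of type II and automorphic representations $\rho^Y_u$ of $\OO(W)(\AAA)$, for $u\in\Sigma$, such that $\rho^Y_u$ lifts to $\sigma_u$. They have the same finite part $\rho^Y_f$ and give the same subspace of $\mathcal H$. This subspace is spanned by real algebraic forms, and $\rho^X_f$ is spanned by real elements of $\mathcal M$.
\end{proposition}

\begin{proof}
Fix $u$. The twisted standard $L$-function
\[
L^S(s,\sigma_u\otimes\eta)=L^S(s,\Ad)\zeta_F^S(s)L^S(s,\eta)
\]
has a pole at $s=1$. By \cite[Theorem 7.2.5]{KR}, $\sigma_u$ therefore has a non-zero theta lift to $\OO(W)$ for some quaternary space $W$ of character $\eta$. By Fact \ref{f:loc}, $W$ is of type II. Let $\rho^Y_u$ be a constituent of the lift. Its archimedean components are given by the table, and
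\begin{equation}\label{eq:LY}
L^S(s,\rho^Y_u)=L^S(s,\Ad)L^S(s,\eta).
\end{equation}
So its restriction to $\SL_1(D)$ has the adjoint Satake parameters of $\Pi_K$. By \cite{LL} and \cite[Theorem 4.1.2]{Ram}, this restriction consists of restrictions of forms in a transfer $\Pi_D$. In particular $\rho^Y_u$ is tempered and contributes to $\mathcal H$.

If $\Sigma=\{u,u'\}$, put $\rho^Y_{u'}=\rho^Y_u\otimes\det_u\det_{u'}$. The two representations give the same forms on $M(W)$.

By Fact \ref{f:glob}, the lift of each $\rho^Y_u$ is non-zero and isomorphic to $\sigma_u$. The global parameter $(\Ad\otimes\eta)\boxplus\eta\boxplus1$ is generic, so $\sigma_u$ has multiplicity one \cite[Theorem 1.5.2]{Art}. Hence the lift equals $\sigma_u$.

Theta lifting is a linear map from automorphic realizations of $\rho^Y_u$ to those of $\sigma_u$. It is injective by \eqref{eq:rallis}. So $\rho^Y_u$ has multiplicity one, and so does $\rho^X_u$. Being self-dual, both are stable under complex conjugation. Finally, the subspace of $\mathcal H$ attached to $\rho_u^Y$ is cut out by the action of $\OO(W)(\AAA_f)$ and by involutions of $M(W)$. It is therefore defined over $\Qb$.
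\end{proof}

From now on $Y=M(W)$. We fix a non-zero real element $\mathfrak p\in\rho^X_f$ and a non-zero real algebraic form $\omega\in\mathcal H$ attached to $\rho^Y_f$. We put
\[
\omega^X_u=\mathfrak p^*\varpi_u,\qquad\omega^Y_u=*_u\omega .
\]

\part{Regulators and periods}

\section{Comparison of the two theta lifts}\label{s:theta}

\subsection{The differential forms}
Let $(V,\omega_u)$ be $(V_u,\omega^X_u)$ or $(W,\omega^Y_u)$. At an indefinite place, a point $z$ decomposes a vector as $x=x^++x^-$. Put $R(x)=-2\pi(x^-,x^-)$. In type II write $x^-=x_4z$. Define
\[
\text{(I)}\quad\kappa(x)=e^{-R(x)},\ \ \mathsf d=dd^c;\qquad\qquad
\text{(II)}\quad\kappa(x)=2^{-1/2}x_4e^{-R(x)},\ \ \mathsf d=-d .
\]
Put $g(x)=\int_1^\infty\kappa(\sqrt t\,x)\,dt/t$. The Kudla--Millson form $\phi(x)$ is the closed smooth form with
\begin{equation}\label{eq:green}
\mathsf dg(x)+\delta(x)=\phi(x),\qquad t\partial_t\phi(\sqrt t\,x)=-\mathsf d\kappa(\sqrt t\,x),\qquad\lim_{t\to\infty}\phi(\sqrt t\,x)=\delta(x).
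\end{equation}
In type II we have $\phi(x)=\sqrt2\,e^{-R(x)}dx_4$, and this fixes the orientations. In type I we have $R(x)=\|s_x\|^2$ for a holomorphic section $s_x$ of a line bundle. Then $\phi(x)=\frac i{2\pi}e^{-R(x)}\nabla s_x\wedge\overline{\nabla s_x}$ modulo the K\"ahler form.

For $x=(x_1,x_2)$, define at the place $u$
\[
\nu_1(x)=\kappa(x_1)\phi(x_2),\qquad\nu_2(x)=\nu_1(x_2,-x_1).
\]
In type II with $\Sigma=\{u,u'\}$, we multiply both by the form $\phi(x_1)\wedge\phi(x_2)$ at $u'$. For $a\in\GL_2^+(F_\infty)$ put
\[
N_i(T,a)=\int_{M(V)}\sum_{T(x)=T}\varphi(h^{-1}x)\,\nu_i(xa)\wedge\omega_u .
\]
This depends only on $a_u$. At $u'$ this follows from \eqref{eq:green} and Stokes' theorem, since $\omega_u$ is closed.

\begin{lemma}\label{l:theta}
There is a unique $1$-form $\beta_T$ in the variable $y_u$ whose value at $y=a\,{}^ta$ on the tangent vector $ae_{ii}{}^ta$ is $N_i(T,a)$. The series
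\[
\Theta_u(\varphi)=\sum_T\beta_T(\bar\partial y_u)\,q^T
\]
is an automorphic $(0,1)$-form of weight $2$, and its coefficients lie in $\sigma_u$.
\end{lemma}

\begin{proof}
Let $k\in\SO(2)$, $E=ke_{11}{}^tk$ and $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. At a point $z$, the part at $u$ of $\nu_1(xk)\wedge\omega_u$ is $e^{-R(x_1)-R(x_2)}$ times
\[
\text{(I)}\quad\tr\Bigl({}^tJEJ\cdot\bigl(P(x_i^+,x_j^+)\bigr)\Bigr),\qquad\qquad
\text{(II)}\quad(x_{1,4},x_{2,4})\,EJ\;{}^t\bigl(l(x_1^+),l(x_2^+)\bigr).
\]
Here $l$ is a linear form. The form $P$ is symmetric, and it is traceless because $\omega_u$ is primitive. Both expressions are linear in $E$, which gives $\beta_T$.

These polynomials are harmonic. On their products with the Gaussian, an element $k\in\mathrm U(2)$ acts in signature $(p,q)$ by $\det(k)^{(p-q)/2}$ and the substitution $(x^+,x^-)\mapsto(x^+k,x^-\bar k)$. In both cases the result is $\det(k)^2$ times the substitution $E\mapsto\bar kE\,{}^t\bar k$. This is the type $(2,0)$ of a $(0,1)$-form of weight $2$. At the other real places the type is $\det^2$. So $\Theta_u(\varphi)$ is the classical form of a theta lift of $\rho^X_u$ or $\rho^Y_u$.
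\end{proof}

We write $\Theta^X_u$ and $\Theta^Y_u$ for the two cases. Neither map is zero, by \eqref{eq:rallis} and the local computation of Lemma \ref{l:arch}.

The Howe quotient maps are defined over $\Qb$. Evaluating them at $\mathfrak p$ and at $\omega$ gives surjections $p^X$ and $p^Y$ from the $\Qb$-valued $U$-invariant Schwartz functions onto a $\Qb$-model of $\sigma_f$. The map $\Theta_u^X$ is $p^X$ followed by an embedding of $\sigma_f$ into $(0,1)$-forms, and likewise for $Y$. Put
\[
\mathcal W=\{w=(\varphi^X,\varphi^Y):p^X(\varphi^X)=p^Y(\varphi^Y)\}.
\]
This space is stable under $\Sp_4(\AAA_f)$. The minimal type of $\sigma_u$ at infinity has multiplicity one. Hence there is $\lambda_u\in\CC^\times$ such that
\begin{equation}\label{eq:lambda}
\Theta^X_u(\varphi^X)=\lambda_u\Theta^Y_u(\varphi^Y)\qquad\text{for all }w\in\mathcal W .
\end{equation}

We call $w$ regular if both of its components are. There is a regular $w$ with non-zero image in $\sigma_f$. Indeed, a cuspidal representation has a non-zero Fourier coefficient at some non-singular $T_0$ \cite{Li}. Integrate a suitable $w$ against the character of $T_0$ over a large compact open subgroup of the Siegel unipotent radical at one finite place. This keeps the coefficient at $T_0$, and it restricts both supports to $T(x)$ close to $T_0$.

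\subsection{The Fourier--Jacobi coefficients}
Let $\varphi$ be regular, and put
\[
G_T(y)=\int_1^\infty\bigl(N_1+N_2\bigr)(T,\sqrt t\,a)\,\frac{dt}t,\qquad y=a\,{}^ta .
\]

\begin{lemma}\label{l:G}\leavevmode
\begin{enumerate}
\item We have $dG_T=-\beta_T$.
\item The sum $\sum_T\sup_{s\ge0}|G_T(y+se_{11})|\,|q^T|$ is bounded by a polynomial in $\|y\|+\|y^{-1}\|$.
\item The limit $J_T=\lim_{s\to\infty}G_T(y+se_{11})$ is zero unless $m=T_{11}\gg0$. In that case
\[
J_T=\pm\int_{Z_m}\sum_{x_2:\,T(x)=T}\varphi(h^{-1}x)\,g_u(\sqrt{y_{22}}\,x_2)\,\delta_{u'}(x_2)\wedge\omega_u .
\]
The factor $\delta_{u'}$ is present only in type II with $r=2$. The sign is $+$ in type I, and depends only on $u$ in type II.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak F\subset\mathcal D_u$ be compact. Let $s(x)$ be the least singular value of a real pair $x$. The differential of $z\mapsto x_i^-$ is given by $x_i^+$. Where both $|x_i^-|\le c\,s(x)$, the pair $x^+$ has least singular value $\gg s(x)$. Where one $|x_i^-|\le c\,s(x)$, we have $|x_i^+|\gg s(x)$. The fibers are algebraic of bounded degree, so the coarea formula gives
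\[
\vol\{z\in\mathfrak F:|x_1^-|\le e_1,\ |x_2^-|\le e_2\}\ll(e_1e_2/s(x)^2)^q ,
\]
where $q=2$ in type I and $q=1$ in type II. For $t=\mathrm{diag}(t_1,t_2)$ with $t_1,t_2\ge1$, it follows that
\begin{equation}\label{eq:est}
e^{-2\pi\tr T(x)}\int_{\mathfrak F}|\nu_i(x\sqrt t)|\ll t_i^{-1/2}s(x)^{-C}e^{-c\|x\|^2}.
\end{equation}
At $u'$ the same bound holds for $\phi\wedge\phi$, without the factor $t_i^{-1/2}$. An independent pair in a fixed lattice satisfies $s(x)\gg\|x\|^{-C}$, where the norm involves all real places. Summing over the lattice gives (2).

For (1), note that $t_2\partial_{t_2}\nu_1-t_1\partial_{t_1}\nu_2$ is exact. Write $\kappa_i=\kappa(\sqrt{t_i}\,x_i)$. By \eqref{eq:green}, the difference is $\kappa_2dd^c\kappa_1-\kappa_1dd^c\kappa_2$ in type I and $d(\kappa_1\kappa_2)$ in type II. So $\beta_T$ is closed on every flat $\{a\,t\,{}^ta\}$. By \eqref{eq:est}, $-G_T$ is its primitive there. Every tangent vector lies in such a flat, so (1) follows.

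For (3), first let $y_{u'}\to\infty$, which replaces $\phi\wedge\phi$ by $\delta\wedge\delta$ at $u'$. Take $a$ upper triangular. Then $y+se_{11}$ is the point $(t_1,1)$ of the flat, with $t_1\to\infty$. By (1) and \eqref{eq:est},
\[
G_T(t_1,1)=\int_1^{t_1}N_2(T,a\sqrt t)\,\frac{dt_2}{t_2}+O(t_1^{-1/2}).
\]
Now use $\phi(\sqrt{t_1}\,x_1)\to\delta(x_1)$ and dominated convergence.
\end{proof}

We next choose potentials $\alpha_u$ on $Z_m$.
\begin{itemize}
\item In type I, $\omega_u$ has integral zero on each component. Let $\alpha_u$ be the function with mean zero on each component and $dd^c\alpha_u=\omega_u$.
\item In type II with $r=2$, the components are compact irreducible quotients of a product of two hyperbolic planes, so $b_3=b_1=0$. Choose $\alpha_u$ with $d\alpha_u=\omega_u$.
\item In type II with $r=1$, choose $\alpha_u$ with $d\alpha_u=\omega_u-\gamma\,dA$. Here $dA$ is the area form and $\gamma$ is locally constant.
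\end{itemize}
With the sign of Lemma \ref{l:G}(3), put $a_u(T,\varphi)=\pm\int_{\tilde Z(T,\varphi)}\alpha_u$.

\begin{lemma}\label{l:FJ}
After a choice of sign in the definition of $a_u$ in type II, which depends only on $u$, the series $\sum_{T_{11}=m}(a_u(T,\varphi)+J_T)q^T$ transforms like a Jacobi form of the level of $\varphi$.
\end{lemma}

\begin{proof}
In type II with $r=1$, we first show that the term $\gamma\,dA$ contributes nothing to $J_T$. On an orbit of $\SO(x_1^\perp)(\AAA)$, the function $\gamma$ is a combination of quadratic characters $\mu$ of the spinor norm. If $\mu$ occurs, then $\rho^Y_u\otimes\mu$ has a non-zero period over $\SO(x_1^\perp)$. A twist of it by a character of the determinant then has a non-zero period over $\OO(x_1^\perp)$, hence a non-zero lift to $\SL_2$. By Fact \ref{f:glob}(1), $L^S(s,\Ad\otimes\mu)L^S(s,\eta\mu)$ has a pole at $s=1$. So $\mu=\eta$.

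If $T\gg0$, the function $g_u(x_2)$ is odd across its geodesic, and its integral against $dA$ vanishes. Otherwise the stabilizer of $x$ is the norm one torus of a CM extension $L/F$, on which the spinor norm is induced by $N_{L/F}$. The contribution is then a multiple of the integral of $\eta\circ N_{L/F}$ over the torus. Since $K$ has a real place, $L\neq K$, and this integral is zero.

In all cases, \eqref{eq:green} and Stokes' theorem now give
\[
a_u(T,\varphi)+J_T=\pm\int_{Z_m}\sum_{x_2:\,T(x)=T}\varphi(h^{-1}x)\,\phi(\sqrt{y_{22}}\,x_2)\wedge\alpha_u ,
\]
where $\phi$ is the product over the indefinite places. When there are two such places, we use
\[
d(g_u\delta_{u'}-\phi_ug_{u'})=\delta_u\delta_{u'}-\phi_u\phi_{u'}
\]
and the vanishing of $\phi_u\wedge\omega_u$ on $Z_m$ for degree reasons. The generating series of the right side is the integral against $\alpha_u$ of a theta series of weight $2$ for $Fx_1\oplus x_1^\perp$. This proves the lemma.
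\end{proof}

\begin{proposition}\label{p:FJ}
For regular $w\in\mathcal W$ and $m\gg0$, the series
\[
\sum_{T_{11}=m}\bigl(a^X_u(T,\varphi^X)-\lambda_ua^Y_u(T,\varphi^Y)\bigr)q^T
\]
is a Jacobi form of the level of $w$.
\end{proposition}

\begin{proof}
The functions $G_T$ and $J_T$ are determined by $\beta_T$. So \eqref{eq:lambda} gives $J^X_T=\lambda_uJ^Y_T$. Subtract the two series of Lemma \ref{l:FJ}.
\end{proof}

\section{Construction of the motivic classes}\label{s:classes}

For each regular $w\in\mathcal W$ fix a level $\mathfrak n(w)$ for both components. Put $Z(T,w)=(Z(T,\varphi^X),Z(T,\varphi^Y))$. This is a pair of cycles, not of cycle classes.

\begin{definition}
A \emph{relation} of type $(w,m)$ is a finitely supported family $(b_T)_{T_{11}=m}$ of algebraic numbers such that $\sum b_Tc(T)=0$ for every Jacobi form of index $m$ and level $\mathfrak n(w)$. Let $\mathcal R$ be the direct sum of the spaces of relations over all $(w,m)$. Define linear maps on $\mathcal R$ by
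\[
\partial b=\sum b_TZ(T,w),\qquad\mathsf r_u(b)=\sum b_Ta_u^X(T,\varphi^X).
\]
\end{definition}

\begin{construction}
Let $(b_T)$ be a relation. By Fact \ref{f:mod}, the divisor $\sum b_T\tilde Z(T,\varphi^X)$ is a $\Qb$-linear combination of divisors of rational functions on $Z_m$ defined over $F$.

Likewise, $\sum b_T\tilde Z(T,\varphi^Y)$ bounds an $(r+1)$-chain on $Z_m$ with algebraic coefficients. If $r=1$, the boundary consists of closed geodesics, so the area of the chain on each component lies in $\pi\Qb$ by the Gauss--Bonnet formula. We subtract algebraic multiples of fundamental cycles to make these areas zero.

Now let $b\in\ker\partial$. Summing over its components, the functions give an element of $\CH^2(X,1)\otimes\Qb$. Its image under $\mathfrak p_*$ is a class $\xi(b)$ in the $\eta$-eigenspace of $\CH^2((A\times A)_K,1)\otimes\Qb$. The chains give a class $c(b)\in H_{r+1}(Y,\Qb)$.
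\end{construction}

\begin{proposition}\label{p:reg}
For $b\in\ker\partial$ we have $\reg_u(\xi(b))=\mathsf r_u(b)=\pm\lambda_u\int_{c(b)}*_u\omega$, with a sign depending only on $u$.
\end{proposition}

\begin{proof}
The Poincar\'e--Lelong formula gives $\int_{Z_m}\log|f|^2\omega_u^X=\alpha_u(\mathrm{div}f)$, which is the first equality. By Proposition \ref{p:FJ}, every relation satisfies $\sum b_Ta^X_u=\lambda_u\sum b_Ta^Y_u$. By Stokes' theorem, the last sum is up to sign the integral of $d\alpha_u$ over the chain. For $r=1$ the term $\gamma\,dA$ integrates to zero, by the normalization of the areas.
\end{proof}

\section{The non-vanishing of the regulator}\label{s:nonv}

\begin{theorem}\label{t:nonv}
The functionals $\mathsf r_u$, for $u\in\Sigma$, are linearly independent over $\CC$ on $\ker\partial$.
\end{theorem}

\subsection{A quantitative Sturm bound}
For $T_{11}=m$ put $t(T)=\det T/m$.

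\begin{lemma}\label{l:sturm}
Fix $\mathfrak n$. There is $C$ such that every Jacobi form $f=\sum c(T)q^T$ of level $\mathfrak n$ and of any index $m$ satisfies, with $B=2+\tr m$,
\[
|c(T)|\le B^C(1+\tr t(T))^{2d}\max\{|c(T')|:\tr t(T')\le C\log B\}.
\]
\end{lemma}

\begin{proof}
View $f$ as a function of $(z,\tau_{12})$, where $z=\tau_{22}$, and put
\[
\Phi(z)=\sup_{\lambda,\mu\in F_\infty}|f(z,\lambda z+\mu)e(m\lambda^2z)|
=\sup_{\lambda,\mu}\Bigl|\sum c(T)\,e\bigl((t(T)+m(\lambda+T_{12}/m)^2)z+2T_{12}\mu\bigr)\Bigr| .
\]
Then $\log\Phi$ is plurisubharmonic, and $\Phi(z)N(\mathrm{Im}\,z)$ is invariant under a fixed congruence subgroup.

Since $d\ge2$, Koecher's principle shows that $\Phi$ is bounded in the standard coordinate at every cusp. By the maximum principle on half planes, its supremum on a cusp neighborhood $N(\mathrm{Im}\,z)\ge c$ is attained on the boundary. This boundary is compact modulo the stabilizer. So there is a compact set $\Omega$ such that $\sup_{\Omega'}\Phi\ll_{\Omega'}\sup_\Omega\Phi$ for every compact set $\Omega'$.

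Let $\Phi_2$ be the supremum of $\Phi$ over the points with all $\mathrm{Im}\,z_v\ge2$. The three circles theorem gives $\sup_\Omega\Phi\le\Phi_2^\theta(\sup_{\Omega'}\Phi)^{1-\theta}$ for some fixed $\Omega'$ and $\theta>0$. Hence $\sup_\Omega\Phi\ll\Phi_2$. By reduction theory, $\Phi(z)\ll\varepsilon^{-2d}\Phi_2$ when all $\mathrm{Im}\,z_v$ equal $\varepsilon\le1$. Taking $\lambda=-T_{12}/m$ we obtain
\begin{equation}\label{eq:coef}
|c(T)|\ll\varepsilon^{-2d}e^{2\pi\varepsilon\tr t(T)}\Phi_2 .
\end{equation}
None of these constants depends on $m$.

Insert \eqref{eq:coef} with $\varepsilon=1$ into the series for $\Phi_2$. For fixed $T_{12}$, the number $t(T)$ runs through a coset of a fixed lattice. The Gaussian sum over $T_{12}$ is $O(B^d)$. So the terms with $\tr t(T)>C\log B$ contribute at most $\Phi_2/2$ if $C$ is large. Thus $\Phi_2$ is at most $B^C$ times the maximum in the statement. Apply \eqref{eq:coef} with $\varepsilon=(1+\tr t(T))^{-1}$.
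\end{proof}

\subsection{The proof of Theorem \ref{t:nonv}}
Suppose that $\sum_uk_u\mathsf r_u$ vanishes on $\ker\partial$, with $k_u\in\CC$. Then it equals $\ell\circ\partial$ for a $\Qb$-linear map $\ell$ from pairs of cycles to $\CC$. Write $\ell(T,w)=\ell(Z(T,w))$ and $a(T,w)=\sum_uk_ua^X_u(T,\varphi^X)$. Every relation annihilates $\ell-a$. So for all regular $w$ and all $m\gg0$,
\begin{equation}\label{eq:jac}
\sum_{T_{11}=m}\bigl(\ell(T,w)-a(T,w)\bigr)q^T\quad\text{is a Jacobi form of level }\mathfrak n(w).
\end{equation}
Fix a regular $w$ with non-zero image in $\sigma_f$.

\medskip\noindent\textbf{Step I.} We show that $\ell(T,w)$ grows polynomially.

Counting lattice vectors over a compact fundamental domain shows that the area of $Z_m$ and the degree of $\tilde Z(T,|\varphi^X|)$ are $O((\tr T)^C)$. The injectivity radius of $Z_m$ is bounded below, independently of $m$. By Cheeger's inequality, the first eigenvalue of a component is $\gg\mathrm{area}^{-2}$. Local elliptic estimates then bound $\sup|\alpha_u|$ by a power of the area. Hence $a(T,w)\ll(\tr T)^C$.

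Let $M(x)$ be the supremum of $|\ell(T,w)|$ over $N(\det T)\le x$. It is finite by \eqref{eq:sym}. Use \eqref{eq:sym} and reduction theory for a congruence subgroup of $\GL_2(\mathcal O_F)$. We can then write each of these values as $\ell(T',w')$, where $w'$ belongs to a fixed finite set of $\SL_2(F)$-translates of $w$, and
\[
N(T'_{11})\ll x^{1/2},\qquad\tr T'\ll x^C .
\]
Apply Lemma \ref{l:sturm} to \eqref{eq:jac} for $w'$ and $m=T'_{11}$. The matrices $T''$ in the maximum satisfy $N(\det T'')\ll x^{1/2}(\log x)^d$. After a translation in the Jacobi group they also satisfy $\tr T''\ll x^C$. By \eqref{eq:sym}, $\ell(T'',w')$ is a value of $\ell(\cdot,w)$ at a matrix of the same determinant. So for large $x$,
\[
M(x)\le x^C\bigl(1+M(x^{2/3})\bigr).
\]
Iteration gives $M(x)\ll x^{3C+1}$.

\medskip\noindent\textbf{Step II.} By Step I and Lemma \ref{l:G}, the series
\[
\Psi(\tau)=\sum_T\Bigl(\ell(T,w)+\sum_uk_uG^X_{u,T}(y)\Bigr)q^T
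\]
converges and has polynomial growth. It satisfies $\bar\partial\Psi=-\Theta$, where $\Theta=\sum_uk_u\Theta^X_u(\varphi^X)$. We show that $\Psi$ is modular of weight $2$.

By construction, $\Psi$ is invariant under a congruence subgroup of the Siegel parabolic. Let $\gamma\in\SL_2(\mathcal O_F)$ be congruent to $1$ modulo $\mathfrak n(w)$. Since $\Theta$ is invariant under $\gamma$, the function $\Psi|\gamma-\Psi$ is holomorphic.

Let $\Psi_m$ be the part of $\Psi$ with $T_{11}=m$. The element $\gamma$ commutes with translations of $\tau_{11}$. Therefore $e(-m\tau_{11})(\Psi_m|\gamma-\Psi_m)$ is independent of $\tau_{11}$, and we may compute it by letting $y_{11}\to\infty$. By Lemma \ref{l:G}, this replaces $\Psi_m$ by zero if $m$ is not totally positive. Otherwise it replaces $\Psi_m$ by
\[
\sum_{T_{11}=m}\bigl(\ell(T,w)-a(T,w)\bigr)q^T+\sum_uk_u\sum_{T_{11}=m}\bigl(a^X_u(T,\varphi^X)+J^X_{u,T}\bigr)q^T .
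\]
Both sums are invariant under $\gamma$, by \eqref{eq:jac} and Lemma \ref{l:FJ}. So $\Psi|\gamma=\Psi$.

The stabilizer of $\Psi$ now contains a congruence subgroup of every root group of $\Sp_4$. These generate a subgroup of finite index in $\Sp_4(\mathcal O_F)$ \cite{Tits}.

\medskip\noindent\textbf{Step III.} The function $\bar\partial^*\Theta^X_u(\varphi^X)$ has scalar weight $2$ and lies in $\sigma_u$. It vanishes because $\sigma^{\rm gen}$ does not contain the type $(2,2)$. The form $\Theta$ is cuspidal and $\Psi$ has moderate growth, so we may integrate by parts:
\[
\langle\Theta,\Theta\rangle=-\langle\bar\partial\Psi,\Theta\rangle=-\langle\Psi,\bar\partial^*\Theta\rangle=0 .
\]
Each $\Theta^X_u(\varphi^X)$ is non-zero and involves only $d\bar\tau_u$. Hence all $k_u$ vanish. \qed

\part{Connection to $L$-values}

\section{Computation of the archimedean integrals}\label{s:int}

At an indefinite place, write the Schwartz form ($\nu_1$ or $\phi\wedge\phi$, times the Gaussian of $T(x)$) in an orthonormal frame as $(\Phi_a)$. Let $(f_a)$ be the dual orthonormal basis of the minimal type. The local factor of \eqref{eq:rallis} for the corresponding coefficient of $\Theta_u$ is
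\[
\mathcal Z=\int\sum_{a,b}\langle h\Phi_a,\Phi_b\rangle\langle hf_a,f_b\rangle\,dh ,
\]
where $dh$ induces the Riemannian volume on the symmetric space.

\begin{lemma}\label{l:arch}
We have $\mathcal Z\sim1$ for $\OO(2,2)$, and $\mathcal Z\sim\pi^{-1}$ for both representations of $\OO(3,1)$.
\end{lemma}

\begin{proof}
The integrand is bi-invariant under the maximal compact subgroup. Each $\Phi_a$ is a quadratic polynomial with algebraic coefficients times $e^{-\pi|x|^2}$, so $\|\Phi_a\|^2\sim\pi^{-2}$.

Consider a hyperbolic rotation with parameter $t$ in a coordinate plane. The normalized matrix coefficient of the Gaussian is $(\cosh t)^{-1}$ for each of the two vectors. Each linear factor in that plane contributes a further $(\cosh t)^{-1}$.

For $\OO(2,2)$, take the pair of matrices $\mathrm{diag}(e^{t_i},e^{-t_i})$ in $\SL_2(\RR)^2$. Put $c_i=\cosh t_i$ and $c_\pm=\cosh(t_1\pm t_2)$. The matrix $(\langle hf_a,f_b\rangle)$ is the scalar $(c_1c_2)^{-2}$. The trace of the normalized Weil coefficient on $\mathcal H_2$ is
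\[
(c_+c_-)^{-2}\Bigl(\frac1{c_+c_-}+\frac{c_+^{-2}+c_-^{-2}}2\Bigr)=\frac{2c_1^2c_2^2}{(c_1^2+c_2^2-1)^4}.
\]
The measure is a rational multiple of $\pi^2\,d(c_1^2)\,d(c_2^2)$. Hence
\[
\mathcal Z\sim\int_1^\infty\!\!\int_1^\infty\frac{2\,da\,db}{(a+b-1)^4}=\frac13 .
\]

For $\OO(3,1)$, put $c=\cosh t$, $s=\sinh t$ and $f(t)=c/s-t/s^2$. Then $(s^2f')'=2f$, so $f(t)\cos\theta$ is harmonic on $\HH_3$ in polar coordinates. Its differential is the matrix coefficient of the minimal type. Thus
\[
(\langle hf_a,f_b\rangle)=\tfrac32\,\mathrm{diag}(f',f/s,f/s).
\]
The normalized Weil coefficients are $\mathrm{diag}(c^{-2},c^{-3},c^{-3})$ for $\phi\wedge\phi$ and $\mathrm{diag}(c^{-4},c^{-3},c^{-3})$ for $\nu_1$. The measure is $4\pi s^2dt$, and $\int_0^\infty2fsc^{-3}dt=\int_0^\infty f'c^{-2}dt$. So, up to non-zero algebraic factors, $\pi\mathcal Z$ equals respectively
\[
\int_0^\infty f'\,\frac{s^2+1}{c^2}\,dt=1,\qquad
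\int_0^\infty f'\Bigl(1-\frac{s^4}{c^4}\Bigr)dt=1-2\int_0^\infty\Bigl(\frac{ts}{c^3}-\frac{s^2}{c^4}\Bigr)dt=\frac23 .\qedhere
\]
\end{proof}

\section{The periods}

\begin{lemma}\label{l:P}
There is $\mathcal P>0$ such that $\|\omega'\|^2\sim\mathcal P$ for every non-zero algebraic $\omega'\in\mathcal H$, of any level. Moreover $\det\bigl(\int_{c_j}*_u\omega\bigr)\in\Qb\,\mathcal P$ for all $c_1,\dots,c_r\in H_{r+1}(Y,\Qb)$.
\end{lemma}

\begin{proof}
Since $\Pi_K$ has no self-twists, restriction of forms in $\Pi_D$ to a connected component preserves inner products up to a rational factor. So we may compute on the locally symmetric space of $D^\times/K^\times$.

By strong multiplicity one, the $\Pi_D$-part of its $j$-th cohomology over $\Qb$ is $\Pi_{D,f}\otimes N^j$, with $\dim N^j=\binom r{j-r}$. The operators $*_u$ act on the second factor. Poincar\'e duality gives perfect pairings $N^j\times N^{3r-j}\to\Qb$. Let $n$ be a real generator of $N^r$, and put $\mathcal P=|n\cup*n|$. The first claim follows.

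The class $c_j$ and the form $\omega$ determine a $\Qb$-linear functional $l_j$ on $N^{r+1}$ with $\int_{c_j}*_u\omega=l_j(*_un)$. If $r=1$, then $N^2$ is dual to $N^1$, so $*n\in\mathcal PN^2$. If $r=2$, the pairing on the plane $N^3$ is alternating. So $\det(l_j(*_un))$ is an algebraic multiple of $*_un\cup*_{u'}n=\pm\mathcal P$.
\end{proof}

\begin{proposition}\label{p:P}
We have $\mathcal P\sim\pi^rL(1,\Ad\otimes\eta)/L(1,\Ad)$.
\end{proposition}

\begin{proof}
At each finite place, some constituent of $\Pi_v|_{\SL_2}$ lifts to $\OO(W_v)$:
\begin{itemize}
\item If $W_v$ is split, this follows from Fact \ref{f:loc}(3).
\item If $\eta_v\ne1$, the same fact gives a lift to one of the two quaternary spaces of character $\eta_v$. These are similar, and conjugation by $\GL_2$ interchanges them.
\item If $W_v$ is anisotropic, then $v$ splits in $K$ and $D$ is ramified above $v$. So $\Pi_v$ is square-integrable, and the lift is given by the Jacquet--Langlands correspondence.
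\end{itemize}
Choose these constituents, spherical almost everywhere, and the holomorphic one at infinity. Their tensor product is automorphic since $\Pi$ has no self-twists \cite{LL}.

Let $h$ be a Hilbert form of weight $2$ in this representation, with algebraic coefficients. Then $\langle h,h\rangle\sim\pi^{-3d}L(1,\Ad)$. Its Petersson product with any form with algebraic coefficients lies in $\Qb\langle h,h\rangle$ \cite{Shi78a}.

Let $\Lambda(h)$ be the Petersson product of $h$ with the genus one Kudla--Millson theta series of $W$, for an algebraic Schwartz function. This is a harmonic $r$-form with parameter $(\Ad\otimes\eta)\oplus1$, so it lies in $\mathcal H$. The cohomology class of the theta series is a holomorphic modular form whose coefficients are classes of special cycles \cite{KM}. Hence $\Lambda(h)/\langle h,h\rangle$ is algebraic.

We apply the inner product formula for lifts from $\SL_2$ to the anisotropic group $\OO(W)$ \cite[Theorem 1.2]{GQT}. By our local choices, the data can be taken so that the finite local factors are non-zero algebraic numbers. At a definite place, the local factor is an algebraic multiple of
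\[
\pi\int_0^\infty(\cosh t)^{-4}\sinh2t\,dt\sim\pi .
\]
At a place of $\Sigma$ the Schwartz form has degree one. This replaces the exponent $-4$ by $-5$ and contributes a squared norm $\sim\pi^{-1}$, so the factor is $\sim1$. Thus
\[
\|\Lambda(h)\|^2\sim\vol(Y)\,\frac{L(1,\Ad\otimes\eta)}{\zeta_F(2)L(2,\eta)}\,\pi^{d-r}\langle h,h\rangle .
\]
Borel's formula \cite{Bor} gives $\vol(Y)\sim\zeta_K(2)\pi^{2r-4d}$. Divide by $\langle h,h\rangle^2$ and apply Lemma \ref{l:P}.
\end{proof}

\section{The main results on connection to $L$-values}\label{s:main}

\begin{proposition}\label{p:lambda}
The numbers $\lambda_u$ of \eqref{eq:lambda} are algebraic.
\end{proposition}

\begin{proof}
Take $w\in\mathcal W$ with non-zero image in $\sigma_f$. Apply \eqref{eq:rallis} to the coefficient of $d\bar\tau_{11}$ at $u$ on both sides of \eqref{eq:lambda}. The finite local factors are algebraic. We have $\|\omega^X_u\|^2\sim1$ and $\|\omega^Y_u\|^2\sim\mathcal P$. By \eqref{eq:LX}, \eqref{eq:LY} and Lemma \ref{l:arch},
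\[
L(1,\Ad\otimes\eta)L(1,\eta)\sim|\lambda_u|^2\,\pi^{-r}\,\mathcal P\,L(1,\Ad)L(1,\eta).
\]
Proposition \ref{p:P} gives $|\lambda_u|^2\sim1$.

The forms $\nu_i$, $\omega^X_u$ and $\omega^Y_u$ are real. Conjugating the Fourier coefficients of \eqref{eq:lambda} therefore gives $\Theta^X_u(\overline{\varphi^X})=\bar\lambda_u\Theta^Y_u(\overline{\varphi^Y})$. In other words,
\[
\lambda_u\,p^X(\overline{\varphi^X})=\bar\lambda_u\,p^Y(\overline{\varphi^Y}).
\]
The two vectors are non-zero and lie in the $\Qb$-model of $\sigma_f$. So $\lambda_u/\bar\lambda_u$ is algebraic, and hence so is $\lambda_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:geo}]
By Theorem \ref{t:nonv} there are $b_1,\dots,b_r\in\ker\partial$ with $\det(\mathsf r_u(b_j))\neq0$. Put $\xi_j=\xi(b_j)$ and $c_j=c(b_j)$. Apply Propositions \ref{p:reg} and \ref{p:lambda}, and absorb the signs into $\lambda_u$.
\end{proof}

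\begin{proof}[Proof of Theorem \ref{thm:L}]
By Theorem \ref{thm:geo} and Lemma \ref{l:P}, we have $\det(\reg_u(\xi_j))\sim\mathcal P$. Proposition \ref{p:P} then gives \eqref{eq:main}.

Suppose that $\Pi$ is square-integrable at a finite place. Harris's factorization theorem \cite[Theorem 1]{Har} then states that $\pi^{2d}\langle h,h\rangle$ is, up to $\Qb^\times$, the product over $v\mid\infty$ of the Petersson norms of algebraic differentials attached to $\Pi$ on a Shimura curve split at $v$. For these differentials we may take pullbacks of $\omega_A$, whose norms are rational multiples of $\Omega_v$. Hence
\[
L(\Sym^2A,2)\sim\pi^{3d}\langle h,h\rangle\sim\pi^d\prod_{v\mid\infty}\Omega_v ,
\]
and \eqref{eq:bei} follows from \eqref{eq:main}.
\end{proof}

\begin{thebibliography}{YZZ13}
\bibitem[ABH26]{ABH} L. A'Campo, H. Bekki, A. Horawa, \emph{On a rank-two case of Beilinson's conjecture}, arXiv:2612.03407.
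\bibitem[Art13]{Art} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[Bei85]{Bei} A. Beilinson, \emph{Higher regulators and values of $L$-functions}, J. Soviet Math. 30 (1985).
\bibitem[Bor81]{Bor} A. Borel, \emph{Commensurability classes and volumes of hyperbolic 3-manifolds}, Ann. Scuola Norm. Sup. Pisa 8 (1981).
\bibitem[BR15]{BR} J. Bruinier, M. Westerholt-Raum, \emph{Kudla's modularity conjecture and formal Fourier--Jacobi series}, Forum Math. Pi 3 (2015).
\bibitem[GQT14]{GQT} W. T. Gan, Y. Qiu, S. Takeda, \emph{The regularized Siegel--Weil formula (the second term identity) and the Rallis inner product formula}, Invent. Math. 198 (2014); numbering as in arXiv:1207.4709.
\bibitem[GS19]{GS} L. Garcia, S. Sankaran, \emph{Green forms and the arithmetic Siegel--Weil formula}, Invent. Math. 215 (2019).
\bibitem[Har93]{Har} M. Harris, \emph{$L$-functions of $2\times2$ unitary groups and factorization of periods of Hilbert modular forms}, J. Amer. Math. Soc. 6 (1993).
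\bibitem[HP23]{HP} A. Horawa, K. Prasanna, \emph{Motivic action for Siegel modular forms}, preprint, 2023.
\bibitem[KM90]{KM} S. Kudla, J. Millson, \emph{Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables}, Publ. Math. IH\'ES 71 (1990).
\bibitem[KR94]{KR} S. Kudla, S. Rallis, \emph{A regularized Siegel--Weil formula: the first term identity}, Ann. of Math. 140 (1994).
\bibitem[LL79]{LL} J.-P. Labesse, R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).
\bibitem[Li92]{Li} J.-S. Li, \emph{Nonexistence of singular cusp forms}, Compositio Math. 83 (1992).
\bibitem[Ma26]{Ma} S. Ma, \emph{Borcherds products approximating Gersten complex}, arXiv:2601.13643.
\bibitem[Mil90]{Mil} J. Milne, \emph{Canonical models of (mixed) Shimura varieties and automorphic vector bundles}, in Automorphic forms, Shimura varieties, and $L$-functions I, Academic Press, 1990.
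\bibitem[Pau05]{Paul} A. Paul, \emph{On the Howe correspondence for symplectic-orthogonal groups}, J. Funct. Anal. 228 (2005).
\bibitem[Pol24]{Pol} A. Pollack, \emph{Automatic convergence for Siegel modular forms}, arXiv:2408.16392; \emph{Automatic convergence for holomorphic modular forms}, arXiv:2603.00838.
\bibitem[PV21]{PV} K. Prasanna, A. Venkatesh, \emph{Automorphic cohomology, motivic cohomology, and the adjoint $L$-function}, Ast\'erisque 428 (2021).
\bibitem[Ram85]{Ram85} D. Ramakrishnan, \emph{Valeurs de fonctions $L$ des surfaces d'Hilbert--Blumenthal en $s=1$}, C. R. Acad. Sci. Paris 301 (1985).
\bibitem[Ram00]{Ram} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\SL(2)$}, Ann. of Math. 152 (2000).
\bibitem[San20]{San} S. Sankaran, \emph{Arithmetic special cycles and Jacobi forms}, arXiv:2002.03499.
\bibitem[Shi78a]{Shi78a} G. Shimura, \emph{The special values of the zeta functions associated with Hilbert modular forms}, Duke Math. J. 45 (1978).
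\bibitem[Shi78b]{Shi78b} G. Shimura, \emph{On certain reciprocity-laws for theta functions and modular forms}, Acta Math. 141 (1978).
\bibitem[SZ15]{SZ} B. Sun, C.-B. Zhu, \emph{Conservation relations for local theta correspondence}, J. Amer. Math. Soc. 28 (2015).
\bibitem[Tit76]{Tits} J. Tits, \emph{Syst\`emes g\'en\'erateurs de groupes de congruence}, C. R. Acad. Sci. Paris 283 (1976).
\bibitem[YZZ09]{YZZ1} X. Yuan, S.-W. Zhang, W. Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. 145 (2009).
\bibitem[YZZ13]{YZZ2} X. Yuan, S.-W. Zhang, W. Zhang, \emph{The Gross--Zagier formula on Shimura curves}, Ann. of Math. Studies 184, 2013.
\end{thebibliography}
\end{document}
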